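\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\hH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ohat}{\widehat{\mathcal O}^{\rm vir}}
\newcommand{\tB}{\widetilde B}
\newcommand{\tV}{\widetilde V}
\newcommand{\red}{{\rm red}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sp}{Sp}
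\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\mC}{mC}

\title{The Nekrasov--Okounkov Index and\\ the Hodge Spectrum of Vanishing Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Donaldson--Thomas invariants have a K-theoretic refinement, due to Nekrasov and Okounkov, and a Hodge-theoretic one, built from vanishing cycles. We prove that the two agree for every oriented projective $(-1)$-shifted symplectic scheme with a torus action scaling the symplectic form. Nothing is assumed about the singularities or the fixed locus. The equality comes from an identity in equivariant K-theory that holds without properness: the symmetrized virtual structure sheaf is a specialization of the motivic Chern class of the Donaldson--Thomas Hodge module. It follows that the Hodge-theoretic invariant is constant in equivariant families, and that the two refined stable pair theories of every local del Pezzo surface coincide.
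\end{abstract}

\section{Introduction}

Let $M$ be a proper moduli space of stable sheaves or stable pairs on a Calabi--Yau threefold~$X$. Its Donaldson--Thomas invariant is the degree of a virtual class. By Behrend's theorem~\cite{Be}, it is also the Euler characteristic of a sheaf $\Phi$ of vanishing cycles. Each description leads to a refinement. If a torus acts on $X$ and scales the volume form by a character $\kappa$, Nekrasov and Okounkov~\cite{NO} replace the virtual class by a K-theory class $\Ohat_M$ and take its equivariant index. The sheaf $\Phi$ underlies a mixed Hodge module~\cite{BBDJS}, so its cohomology has a Hodge spectrum $\Sp(M;y)$, which is the $\chi_{-y}$-genus when the monodromy is trivial. These refinements are expected to agree; see \cite[Section~8.5]{Sz2}, \cite[Section~1]{De} and \cite[Remark~0.2]{Th}. The comparisons known to us localize with respect to a torus \emph{preserving} the volume form, and need control of its fixed locus. There may be no such torus, as for the canonical bundle of a del Pezzo surface of degree at most five.

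We prove the expected formula
\[
\chi\big(M,\Ohat_M\big)=\Sp\big(M;\kappa^{-1}\big)
\]
in general (Theorem~\ref{main}). Locally $M$ is the critical locus of a function $f$, and the Koszul complex $(\Omega^\bullet,df\wedge)$ has two natural filtrations. Powers of the Jacobian ideal produce $\Ohat_M$, while Saito's microlocal $V$-filtration produces the graded de Rham complex of $\Phi$. A d\'evissage argument turns this into a global identity in K-theory, with no need to glue the Koszul complexes themselves. Cartan's formula then shows that the torus weight of a cohomology class records its Hodge degree.

\section{The K-theoretic invariant}\label{secK}

We work over $\C$. Let $T$ be a torus and $\kappa$ a character of $T$, also viewed as a one-dimensional representation. The action on functions is $(\tau g)(x)=g(\tau^{-1}x)$. We replace $T$ by a finite cover whenever a fractional power of $\kappa$ is needed.

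Throughout, $M$ is the classical truncation of a derived scheme with a $T$-action and a $(-1)$-shifted symplectic form~\cite{PTVV} of weight $\kappa$. We assume that $M$ is quasi-projective, with a $T$-linearized ample line bundle. Write $K^T(M)$ for the Grothendieck group of equivariant coherent sheaves. By \cite[Theorems~5.18 and~6.6]{BBJ}, $M$ has the following classical structures, which are all that the proof uses.
\begin{enumerate}
\item[(i)] A d-critical structure $s$ of weight $\kappa$, in the sense of~\cite{J}. Thus $M$ is covered by \emph{charts} $(R,U,f)$. Here $R\subset M$ is open and is embedded in a smooth variety $U$ as the zero scheme of $df$. The function $f$ vanishes on $R_\red$, and $s|_R$ is the class of $f$ modulo $I^2$, where $I$ is the ideal of $R$.
\item[(ii)] An equivariant perfect obstruction theory $E\to\mathbb L_M$ with an equivariant symmetry $E^\vee[1]\otimes\kappa\cong E$. In particular, the obstruction sheaf is $\Ob=\Omega_M\otimes\kappa^{-1}$.
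\item[(iii)] A cover by \emph{Darboux charts}. On these, after forgetting $T$, the symmetric obstruction theory $E$ is isomorphic to the Hessian one, $[T_U|_R\to\Omega_U|_R]$.
\end{enumerate}
We also fix an \emph{orientation}: an equivariant line bundle $L$ with an equivariant isomorphism $L^2\cong\det E$.

As $M$ is covered by invariant affine open sets, \cite[Proposition~2.43]{J} gives a finite atlas of \emph{equivariant} charts, where $T$ acts on $U$ and $f$ has weight $\kappa$. We may add to $f$ the squares of new variables of weight $\kappa^{1/2}$. So we can assume that these charts, and those of a finite Darboux cover, have one even dimension $n$ and non-constant $f$. From now on all charts have dimension $n$.

A \emph{transition germ} between two charts at $x\in R\cap R'$ is a germ of a biholomorphism $\Psi\colon(U,x)\to(U',x)$ which is the identity on the analytic space $M$ and satisfies $f'\circ\Psi=f$. The following is proved in Appendix~\ref{appA}.

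\begin{Lemma}\label{moser}
Transition germs exist between any two charts at every point of their overlap.
\end{Lemma}

At a point $x\in R$, both $E|_x$ and the Hessian complex $[T_xU\otimes\kappa\to T_x^*U]$ have cohomology groups $T_xM\otimes\kappa$ and $T_x^*M$. Taking determinants gives isomorphisms
\[
\iota_U(x)\colon\ \det E|_x\longrightarrow\omega_U^2|_x\otimes\kappa^{-n}.
\]
They commute with transition germs, and with $T$ if the chart is equivariant. On a Darboux chart they depend algebraically on $x$. They therefore identify $\det E|_{M_\red}$ with the canonical bundle of \cite[Theorem~2.28]{J}, which is glued from the bundles $\omega_U^2|_{R_\red}$.

Let $Q_U$ be the $\Z/2$-torsor on $R$ of local isomorphisms $L\to\omega_U\otimes\kappa^{-n/2}$ over $R_\red$ with square~$\iota_U$. We write $\otimes\,Q_U$ for the twist by its sign local system. By construction,
\begin{equation}\label{orient}
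L|_{R_\red}=\omega_U|_{R_\red}\otimes\kappa^{-n/2}\otimes Q_U,
\end{equation}
compatibly with $T$ and with transition germs. After refining the equivariant atlas, $L$ and $\omega_U$ are trivialized by semi-invariant sections, so $Q_U$ is given by the square root of a semi-invariant unit. Lifting this unit and shrinking $U$, we may assume that $Q_U$ extends equivariantly to $U$.

We next recall the virtual structure sheaf. Choose an equivariant resolution $E^\vee=[E_0\to E_1]$ by vector bundles. The construction of~\cite{BF} gives a cone $C\subset E_1$, invariant under translation by~$E_0$. A \emph{presentation} is a surjection $P\to\Ob$ from a vector bundle, defined on a Zariski or analytic open subset of $M$. Let $C_P\subset P$ be the preimage of $C$ under a local lift $P\to E_1$. By translation invariance, it does not depend on the lift. Let
\[
\Kos(P)=\Lambda^\bullet P^\vee\otimes\cO_{C_P}
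\]
be the Koszul complex, where $\cO_{C_P}$ is viewed as a quotient of $\Sym P^\vee$. Part (1) of the next lemma is a form of the gluing of Koszul homology sheaves due to Kiem and Savvas~\cite{KS}.

\begin{Lemma}\label{cone}
\begin{enumerate}
\item[$1.$] A morphism $g\colon P\to P'$ over $\Ob$ induces isomorphisms $\cH_i\Kos(P')\to\cH_i\Kos(P)$ that do not depend on $g$. Thus these sheaves glue to equivariant coherent sheaves $\cT_i$ on $M$.
\item[$2.$] For a chart and $P=\Omega_U|_R\otimes\kappa^{-1}$, the cone $C_P$ is the normal cone $\Spec\Gr_I\cO_U$, embedded by the map $T_U|_R\otimes\kappa\to I/I^2$, $v\mapsto v(f)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $g$ is surjective, then locally $C_P=C_{P'}\times_M\ker g$, so $g^*$ is a quasi-isomorphism. In general, let $j,j'$ be the inclusions of $P,P'$ into the presentation $P\oplus P'$. The map $(g,1)\colon P\oplus P'\to P'$ is surjective and has $j'$ as a section. On homology, $j'^*$ is therefore inverse to $(g,1)^*$, and $g^*=j^*(j'^*)^{-1}$. This does not involve $g$, and $j^*$ is invertible by symmetry. Being canonical, these isomorphisms commute with $T$. Taking $P=E_1$ shows that $\cT_i$ is coherent and equivariant.

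Part (2) holds on a Darboux chart by the definition of $C$. It follows for all charts from Lemma~\ref{moser}, since equality of closed subschemes can be checked on analytic germs.
\end{proof}

For $P=E_1$, the sum $\sum_i(-1)^i[\cT_i]$ is the usual virtual structure sheaf. The symmetrized version of~\cite{NO} is
\begin{equation}\label{Ohat}
\Ohat_M=\sum_i(-1)^i[\cT_i\otimes L]\in K^T(M).
\end{equation}
For projective $M$, the \emph{Nekrasov--Okounkov index} is the virtual character $\chi(M,\Ohat_M)$ of $T$.

\section{The Hodge-theoretic invariant}

We normalize the vanishing cycle functor $\varphi_f$ so that it preserves perverse sheaves.

\begin{Theorem}[{\cite[Theorem~6.9]{BBDJS}}]\label{bbdjs}
There is a mixed Hodge module $\Phi$ on $M$, with a finite order automorphism $\mu$, and there are isomorphisms
\[
\Phi|_R\cong\varphi_f\Q^H_U[n](n/2)\otimes Q_U
\]
on the charts, taking $\mu$ to the semisimple part of the monodromy. If $\Psi$ is a transition germ at~$x$, then near $x$ the isomorphisms for the two charts differ by $\Psi^*$.
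\end{Theorem}

The last sentence is the compatibility with embeddings of charts in~\cite{BBDJS}, in codimension zero, where no Thom--Sebastiani isomorphism enters. It applies to analytic germs because it can be checked on perverse sheaves, for which the cited theorem also holds in the analytic category.

Over $\C$ we have $\Phi=\bigoplus_{a\in[0,1)}\Phi_a$, where $\mu=e^{2\pi ia}$ on $\Phi_a$. For a locally closed $Y\subset M$, the \emph{Hodge spectrum} is
\[
\Sp(Y;y)=\sum_{j,p,a}(-1)^j\dim\Gr_F^p\hH_c^j(Y,\Phi_a)\,y^{p+a}.
\]
It is additive over stratifications of $Y$, and it makes no reference to $T$.

The spectrum has a version on the level of sheaves. For a filtered left $\cD_U$-module $(\cN,F)$, the complex $\Gr^p_F\DR\cN$ has the term $\Omega_U^{n-i}\otimes\Gr^F_{n-i-p}\cN$ in degree $-i$. Put
\[
\cG_i^r=\cH^{-i}\Gr_F^p\DR\Phi_a,\qquad r=p+a .
\]
By Saito's theory \cite[Section~2]{Sa1}, \cite[Section~2]{Sa2}, these are coherent sheaves on $M$, and almost all vanish. They can be computed from any local embedding in a smooth variety, compatibly with maps between embeddings. They are functorial for morphisms of filtered $\cD$-modules.

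We need their explicit description on a chart. Let $B=\cO_U[\partial_t]\subset\tB=\cO_U[\partial_t,\partial_t^{-1}]$, where $t$ and a vector field $v$ act by
\begin{equation}\label{action}
t(g\partial_t^j)=fg\,\partial_t^j-jg\,\partial_t^{j-1},\qquad
v(g\partial_t^j)=v(g)\,\partial_t^j-v(f)g\,\partial_t^{j+1}.
\end{equation}
Let $F_p$ consist of the elements of degree at most $p$ in $\partial_t$. The module $B$ carries the Kashiwara--Malgrange filtration, and $\tB$ the microlocal $V$-filtration. Both are decreasing filtrations $V^\alpha$ by $\cD_U$-submodules, indexed by $\frac1N\Z$ for some $N$. We use the following facts from \cite[Section~2]{Sa3} and \cite[Section~1.1]{MSS1}.
\begin{enumerate}
\item[(V1)] $\partial_t$ maps $F_pV^\alpha\tB$ isomorphically onto $F_{p+1}V^{\alpha-1}\tB$, and $\partial_tt-\alpha$ is nilpotent on $\Gr_V^\alpha\tB$.
\item[(V2)] For $a\in[0,1)$, the $e^{2\pi ia}$-eigenspace of $\varphi_f\Q_U^H[n]$ has underlying filtered module $(\Gr_V^{-a}\tB,F)$. This also fixes our convention for the direction of the monodromy.
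\item[(V3)] $\cO_U\subset V^{>0}B$, and $V^\alpha\tB=V^\alpha B\oplus F_{-1}\tB$ for $\alpha\le1$.
\item[(V4)] For $\alpha>0$, we have $tF_pV^\alpha B=F_pV^{\alpha+1}B$, and $\Gr^F\Gr_V^\alpha B$ is coherent over $\Sym T_U$.
\end{enumerate}

On an equivariant chart, let $T$ act on $\tB$ by giving $\partial_t$ the weight $\kappa^{-1}$. By~\eqref{action}, this is compatible with the action on $\cD_U$ and gives $t$ the weight $\kappa$. It preserves $F$, and it preserves $V$ by uniqueness of the $V$-filtration. We let $T$ act on $\Phi_a|_R$ through the module
\begin{equation}\label{Na}
\cN_a=\Gr_V^{-a}\tB\otimes\kappa^{a}\otimes Q_U .
\end{equation}

These actions agree on overlaps. Indeed, if $\Psi$ is a transition germ at $x$ and $\tau\in T$, then $\tau\Psi\tau^{-1}$ is a transition germ at $\tau x$. The actions of $\tau$ on the two charts intertwine $\Psi^*$ with $(\tau\Psi\tau^{-1})^*$, and by Theorem~\ref{bbdjs} both are the gluing map of $\Phi$. So each $\tau\in T$ acts on the filtered $\cD$-module of $\Phi_a$. The induced action on $\cG^r_i$ is algebraic, because it is algebraic on charts. Define
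\[
\mC_y(\Phi)=\sum_{r,i}(-1)^i\,y^r\,[\cG_i^r]\in K^T(M)\big[y^{\pm1/N}\big].
\]
Up to the sign of $y$, this is an equivariant form of the motivic Chern class of~\cite{BSY}, with the spectral grading of~\cite{MSS2}. The twist by $\kappa^a$ in~\eqref{Na} is chosen to make the following true.

\begin{Proposition}\label{rigid}
If $M$ is projective, then $\chi(M,\mC_y(\Phi))=\Sp(M;y)$, with $T$ acting trivially.
\end{Proposition}

\begin{proof}
Work first on an equivariant chart. Let $\xi\in\operatorname{Lie}T$ act on $\cO_U$ by the vector field $v$, and put $k=d\kappa(\xi)$, so that $v(f)=kf$. On $\tB$ we have
\[
\xi(g\partial_t^j)=\big(v(g)-jkg\big)\partial_t^j,\qquad
\partial_tt(g\partial_t^j)=fg\,\partial_t^{j+1}-jg\,\partial_t^j .
\]
Comparison with~\eqref{action} gives $\xi=v+k\,\partial_tt$. Hence $\xi$ acts on $\cN_a$ as $v+k(\partial_tt+a)$. By Cartan's formula, it acts on $\DR\cN_a$ as
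\[
\nabla\iota_v+\iota_v\nabla+k(\partial_tt+a),
\]
where $\iota_v$ is contraction with $v$. The last term is nilpotent by (V1).

Let $Y\subset R$ be invariant and open. Then $\hH^*(Y,\Phi_a)$ is the algebraic de Rham cohomology of $\cN_a$ on an invariant open subset of $U$. It is a finite-dimensional rational representation of $T$ on which $\operatorname{Lie}T$ acts nilpotently, so it is trivial. By Mayer--Vietoris, every $\tau\in T$ acts unipotently on $\hH^*(M,\Phi_a)$.

Since $M$ is projective, strictness of the Hodge filtration \cite[Theorem~2.14]{Sa2} gives isomorphisms
\[
\hH^j\big(M,\Gr_F^p\DR\Phi_a\big)\cong\Gr^p_F\hH^j(M,\Phi_a),
\]
natural for filtered morphisms. So the trace of $\tau$ on the left side is the dimension of the right side. The alternating sum of these traces can be computed from the cohomology sheaves $\cG_i^{p+a}$, which gives the result.
\end{proof}

\section{Two filtrations on the Koszul complex}

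On an equivariant chart, let $K_U$ be the equivariant complex with terms
\[
K_U^{-i}=\Omega_U^{n-i}\otimes\kappa^{i-n/2}
\]
and differential $df\wedge$. Its cohomology is annihilated by $I$.

Let $\tV^\beta\subset\cO_U$ be the ideal induced by $V^\beta\tB$ on $\Gr_0^F\tB=\cO_U$. These are the microlocal multiplier ideals of~\cite{MSS1}. By (V1) and (V3),
\begin{equation}\label{grF}
\Gr^F_pV^\alpha\tB=\tV^{\alpha+p}\partial_t^p,\qquad \tV^\beta=\cO_U\ \text{ for }\beta\le0 .
\end{equation}

\begin{Lemma}\label{stable}
We have $I\tV^\beta\subset\tV^{\beta+1}$ for all $\beta$, with equality along $R$ for $\beta\gg0$.
\end{Lemma}

\begin{proof}
A vector field $v$ preserves $V^\alpha\tB$ and acts on $\Gr^F\tB$ as $-v(f)\partial_t$. This gives the inclusion.

For $0<\alpha\le1$, (V3) shows that $A=\Gr^FV^\alpha B$ is $\bigoplus_{p\ge0}\tV^{\alpha+p}\partial_t^p$. The element $t$ acts on $A$ as~$f$. By (V4), $A/fA=\Gr^F(V^\alpha B/V^{\alpha+1}B)$, and this module is finitely generated over $\Sym T_U$. Hence
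\[
\tV^{\alpha+p+1}=I\tV^{\alpha+p}+f\tV^{\alpha+p+1}\qquad\text{for }p\gg0 .
\]
As $f$ vanishes at the points of $R$, Nakayama's lemma removes the last term.
\end{proof}

We thus have two decreasing filtrations of $K_U$ by subcomplexes,
\[
V^\beta K_U^{-i}=\tV^{\beta-i}K_U^{-i},\qquad G^mK_U^{-i}=I^{m-i}K_U^{-i},
\]
where $I^m=\cO_U$ for $m\le0$. Both are preserved by $T$ and by transition germs.

\begin{Proposition}\label{ss}
Each of these filtrations gives a spectral sequence of equivariant coherent $\cO_R$-modules, starting at the first page. It degenerates after finitely many steps, and converges to $\cH^*(K_U)$ with a finite filtration. After twisting by $Q_U$, the parts of total degree $-i$ of the first pages are
\begin{align}
\cH^{-i}(\Gr_VK_U)\otimes Q_U&=\bigoplus_r\cG_i^r|_R\otimes\kappa^{-r},\label{E1V}\\
\cH^{-i}(\Gr_GK_U)\otimes Q_U&=\cT_i|_R\otimes\big(\omega_U\otimes\kappa^{-n/2}\otimes Q_U\big).\label{E1G}
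\end{align}
Under these identifications, transition germs act as the identity on $\cG^r_i$ and $\cT_i$, and in the natural way on the line bundle in~\eqref{E1G}.
\end{Proposition}

\begin{proof}
Let $W$ be either filtration. Up to a line bundle, $\Gr_WK_U$ is the Koszul complex of a graded module over $\Sym T_U|_R$. This module is finitely generated, by Lemma~\ref{stable} in the case $W=V$. So its Koszul homology is a coherent $\cO_R$-module, and $\Gr_W^\beta K_U$ is acyclic for $\beta\gg0$.

For large $\beta$ and all $l\geq 0$, it follows that along $R$ the inclusion of $W^{\beta+l}K_U=I^lW^\beta K_U$ into $W^\beta K_U$ is a quasi-isomorphism. By Artin--Rees, for $l\gg0$ its image on cohomology lies in $I\cdot\cH^*(W^\beta K_U)$. By Nakayama, $W^\beta K_U$ is acyclic along $R$. We may therefore replace $K_U$ by the finitely filtered complex $K_U/W^\beta K_U$. This proves the statements on convergence.

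By~\eqref{grF}, the term of degree $-i$ in $\Gr_F^p\DR\cN_a$ is
\[
\Omega_U^{n-i}\otimes\big(\Gr_{\tV}^{\beta-i}\cO_U\big)\partial_t^{n-i-p}\otimes\kappa^a\otimes Q_U,
\qquad \beta=n-p-a,
\]
and the differential is $-df\wedge$. The factor $\partial_t^{n-i-p}\otimes\kappa^a$ has weight $\kappa^{i-\beta}$. So, up to the sign of the differential, this complex is $\Gr_V^\beta K_U\otimes\kappa^{n/2-\beta}\otimes Q_U$. Because of the Tate twist in Theorem~\ref{bbdjs}, its cohomology sheaves are the $\cG^r_i$ with $r=p+a-n/2=n/2-\beta$. This proves~\eqref{E1V}, and Theorem~\ref{bbdjs} gives the action of transition germs.

Finally, use $\Omega_U^{n-i}=\Lambda^iT_U\otimes\omega_U$. By Lemma~\ref{cone}(2),
\[
\Gr_GK_U=\Kos\big(\Omega_U|_R\otimes\kappa^{-1}\big)\otimes\omega_U\otimes\kappa^{-n/2}.
\]
A transition germ preserves the function and is the identity on $\Omega_M$. It therefore acts on the first factor through a morphism of presentations. Now apply Lemma~\ref{cone}(1).
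\end{proof}

Equalities in K-theory cannot be checked on an open cover, and we do not know that the sheaves $\cH^*(K_U)\otimes Q_U$ glue. The following device deals with both points.

A \emph{system} consists of an equivariant coherent sheaf $A_U$ on $R$ for each chart of our equivariant atlas, together with an isomorphism of analytic stalks $\Psi^*\colon A_{U',x}^{\rm an}\to A_{U,x}^{\rm an}$ for each transition germ. These maps are $\cO^{\rm an}_{M,x}$-linear, and no cocycle condition is imposed. Morphisms of systems are equivariant maps commuting with all $\Psi^*$. Systems form an abelian category.

An equivariant coherent sheaf on $M$ defines a system in which every $\Psi^*$ is the identity. Call a system \emph{global} if it is isomorphic to one of these. Call it \emph{admissible} if it has a finite filtration with global quotients.

\begin{Lemma}\label{devissage}
Subquotients and extensions of admissible systems are admissible. The sum of the classes of the global quotients defines a class $[A]\in K^T(M)$, which is independent of the filtration and additive in exact sequences.
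\end{Lemma}

\begin{proof}
By Lemma~\ref{moser}, there is a transition germ at every point of every overlap. So the components of a morphism between global systems agree on the analytic stalks of overlaps. By faithful flatness they agree algebraically, and they glue. The same argument shows that a subsystem of a global system is global.

Thus the global systems form a full subcategory, closed under subobjects and quotients, and equivalent to the category of equivariant coherent sheaves on $M$. This gives the first statement. It also shows that the sum of classes is unchanged when a filtration is refined. The Schreier refinement theorem then gives independence of the filtration, and additivity follows.
\end{proof}

\section{Comparison of the invariants}

We can now prove the main theorem.

\begin{Theorem}\label{main}
Let $M$ be a quasi-projective oriented $(-1)$-shifted symplectic scheme with a linearized action of a torus $T$ scaling the form by $\kappa$, as in Section~$\ref{secK}$. Then
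\begin{equation}\label{sheaf}
\Ohat_M=\mC_y(\Phi)\big|_{y=\kappa^{-1}}\qquad\text{in }K^T(M).
\end{equation}
If $M$ is projective, then
\begin{equation}\label{number}
\chi\big(M,\Ohat_M\big)=\Sp\big(M;\kappa^{-1}\big).
\end{equation}
\end{Theorem}

\begin{proof}
After twisting by $Q_U$, the spectral sequences of Proposition~\ref{ss} are spectral sequences of systems. Both converge to the systems $H^{-i}=(\cH^{-i}(K_U)\otimes Q_U)_U$.

The first page~\eqref{E1V} is global. By Lemma~\ref{devissage}, all later pages and the systems $H^{-i}$ are admissible. Alternating sums of classes do not change from one page to the next, so
\[
\sum_i(-1)^i[H^{-i}]=\sum_{r,i}(-1)^i\kappa^{-r}[\cG_i^r].
\]

Filter the first page~\eqref{E1G} by powers of the nilradical $\mathfrak n\subset\cO_M$. By~\eqref{orient}, the quotients are the global systems $(\mathfrak n^j\cT_i/\mathfrak n^{j+1}\cT_i)\otimes L$. So this page is admissible, with class $[\cT_i\otimes L]$ in degree $-i$. The same argument now gives
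\[
\sum_i(-1)^i[H^{-i}]=\sum_i(-1)^i[\cT_i\otimes L].
\]
In view of~\eqref{Ohat}, this proves~\eqref{sheaf}. Proposition~\ref{rigid} gives~\eqref{number}.
\end{proof}

\begin{Remark}
Formula~\eqref{number} contains several known results. For $\kappa=1$, together with virtual Riemann--Roch~\cite{FG}, it gives Behrend's theorem~\cite{Be} for these spaces. For smooth $M$, it is the rigidity of the $\chi_y$-genus. For an isolated quasi-homogeneous critical point, it is Steenbrink's computation of the spectrum from the graded Jacobian ring~\cite{St}; the relation between the microlocal $V$-filtration and the Koszul complex at an isolated critical point is treated in~\cite{JKSY}. That the index depends only on $\kappa$ is the rigidity theorem of~\cite{NO}.

The closest earlier comparison is unpublished work of Maulik, reported in \cite[Section~8.5]{Sz2}, which relates the two refinements under additional hypotheses. The localization theorem of Descombes~\cite{De} yields~\eqref{number} when a subgroup $\C^*\subset\ker\kappa$ has a smooth fixed locus, for instance finitely many reduced points. The example in Appendix~\ref{appB} has no such subgroup.
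\end{Remark}

Each side of~\eqref{number} now acquires the properties of the other.

\begin{Corollary}\label{cor1}
Suppose that $\kappa\ne1$.
\begin{enumerate}
\item[$1.$] For projective $M$, the Nekrasov--Okounkov index, as a function of $\kappa$, depends only on the underlying oriented d-critical scheme. In particular, it does not depend on the torus action. For any finite stratification $M=\bigsqcup Y_j$, invariant or not, it equals $\sum_j\Sp(Y_j;\kappa^{-1})$.
\item[$2.$] Consider a projective family over a smooth connected curve, with a fibrewise $T$-action, an equivariant relative perfect obstruction theory, and an equivariant square root of its determinant. Suppose that each fibre $M_b$, with the restricted data, is as in Section~$\ref{secK}$. Then $\Sp(M_b;y)$ does not depend on $b$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Part (1) is immediate from~\eqref{number}. In (2), the left side of~\eqref{number} is constant, by deformation invariance of virtual Euler characteristics~\cite{FG,Qu}. As $\kappa\neq1$, it determines the spectrum.
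\end{proof}

\begin{Example}
Let $S$ be a del Pezzo surface, $X$ the total space of $K_S$, and $M=P_m(X,\beta)$ a moduli space of stable pairs. Every proper curve in $X$ is supported on the zero section, so $M$ is projective. It has its usual $(-1)$-shifted symplectic enhancement, obtained by framing complexes on $\PP(K_S\oplus\cO_S)$ along the divisor at infinity~\cite{PTVV,Spa}, and the orientation of~\cite{NO}. Scaling the fibres of $K_S$ scales the symplectic form. So the K-theoretic and Hodge-theoretic refined stable pair invariants of $X$ agree for all $S$, $\beta$ and $m$.
\end{Example}

Properness is needed in~\eqref{number}. For $M=\C$ with a coordinate of weight $w\neq1$, the index is
\begin{equation}\label{line}
\kappa^{-1/2}\,\frac{w-\kappa}{1-w},
\end{equation}
while $\Sp(M;y)=-y^{1/2}$. The two agree in the limit $w\to\infty$, and this is a general phenomenon.

\begin{Corollary}
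Let $\sigma\colon\C^*\to\ker\kappa$ be a cocharacter whose fixed locus $M^\sigma$ is projective. Define $\chi(M,\Ohat_M)$ by localization. For a connected component $Z\subset M^\sigma$, let $Z^+$ be the set of $x$ such that $\lim_{z\to0}\sigma(z)x$ exists and lies in $Z$. Then, for generic $\tau\in T$,
\[
\lim_{z\to0}\chi\big(M,\Ohat_M\big)(\sigma(z)\tau)=\sum_Z\Sp\big(Z^+;\kappa(\tau)^{-1}\big).
\]
\end{Corollary}

\begin{proof}
Since $\sigma$ preserves the symplectic form, the derived fixed locus is again $(-1)$-shifted symplectic of weight $\kappa$. Its obstruction theory is the $\sigma$-invariant part $E^0$ of $E|_Z$. Let $E^-$ be the part of negative $\sigma$-weight, and $m_Z$ its virtual rank. By symmetry, $E|_Z=E^0+E^--(E^-)^\vee\otimes\kappa$ in K-theory. Thus $L\otimes(\det E^-)^{-1}\otimes\kappa^{m_Z/2}$ is an orientation of $Z$.

We argue as in \cite[Section~7]{NO}. In the virtual localization formula~\cite{FG,Qu}, the class $\Ohat_Z$ is multiplied by one factor~\eqref{line} for each K-theoretic Chern root $w$ of $E^-$, with inverse factors for roots of negative multiplicity. All these roots tend to infinity as $z\to0$. So the limit is
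\[
\sum_Z\big({-\kappa^{-1/2}}\big)^{m_Z}\chi\big(Z,\Ohat_Z\big).
\]
Let $\Phi_Z$ be the Hodge module of $Z$ with this orientation. By \cite[Theorem~1.1]{De},
\[
\hH^*_c(Z^+,\Phi)\cong\mathbb L^{m_Z/2}\otimes\hH^*(Z,\Phi_Z)
\]
as monodromic mixed Hodge structures. The half Tate object $\mathbb L^{1/2}$ multiplies spectra by $-y^{1/2}$. It remains to apply~\eqref{number} to each $Z$.
\end{proof}

\appendix

\section{Isomorphisms of critical charts}\label{appA}

We prove Lemma~\ref{moser} by Moser's homotopy method; related arguments appear in \cite{J,BBDJS}. Any two embeddings of an analytic germ into smooth germs of the same dimension are isomorphic. So we may assume that $U=U'$, with the same ideal $I$. Both functions represent $s$, so $h=f'-f$ lies in $I^2$.

For $c\in\C$, the partial derivatives of $f_c=f+ch$ lie in $I$. Let $\Delta\subset\C$ be the set of $c$ for which they span $I/\mathfrak m_xI$. It is Zariski open and contains $0$ and $1$. In particular, it is connected.

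Near a point $(x,c_0)$ of $U\times\Delta$, the derivatives of $f_c$ along $U$ generate $I\cO_{U\times\Delta}$, by Nakayama's lemma. As $h\in I^2$, we can write $h=-v(f_c)$ there, for a holomorphic vector field $v$ along $U$ with coefficients in $I\cO_{U\times\Delta}$. The vector field $\partial_c+v$ annihilates $f+ch$, and it restricts to $\partial_c$ on the analytic subspace $M\times\Delta$. For $c$ near $c_0$, its flow gives an isomorphism of germs $(U,f_{c_0})\cong(U,f_c)$ which is the identity on $M$. Composing finitely many of these along a path from $0$ to $1$ in $\Delta$ gives a transition germ.\qed

\section{A non-reduced example}\label{appB}

Let $U$ be the total space of $\cO_{\PP^1}(-m)$, $m\ge1$, with fibre coordinate $u$ of weight $\lambda=\kappa^{1/2}$. Let $f=qu^2$, where $q\in H^0(\cO_{\PP^1}(2m))$ has simple zeros. The critical locus $M$ is $\PP^1$ with $2m$ embedded points. We take $L=\omega_U|_M\otimes\kappa^{-1}$ and compute both sides of~\eqref{number} directly.

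Write $\cO_{\PP^1}(1)=1+h$ in K-theory, so that $h^2=0$ and $\chi(1)=\chi(h)=1$. Localizing $K_U$ to the zero section gives
\begin{align*}
\chi\big(M,\Ohat_M\big)
&=\chi\left(\PP^1,\ \frac{(\cO(-2)-\lambda^2)(\lambda\cO(m)-\lambda^2)}{\lambda^2\,(1-\lambda\cO(m))}\right)\\
&=\lambda^{-1}\chi\Big(\PP^1,\ 1-\lambda^2+\big(m(1+\lambda)^2-2\big)h\Big)
=2m+(m-1)\big(\lambda+\lambda^{-1}\big).
\end{align*}

Near a zero of $q$, the function is $xu^2$, whose vanishing cycles are computed in \cite[Proposition~B.1]{Sz1}. That computation shows that $\Phi_0$ is a sum of $2m$ skyscrapers of type $(0,0)$. It also shows that $\Phi_{1/2}$ is the intersection complex of the sign local system of the double cover $\Sigma\to\PP^1$ branched at the zeros of $q$, with Tate twist $(1)$. So the cohomology lies in degree zero and equals $\Q^{2m}\oplus H^1(\Sigma)(1)$, with $\mu=-1$ on the second summand. As $\Sigma$ has genus $m-1$,
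\[
\Sp(M;y)=2m+(m-1)\big(y^{-1/2}+y^{1/2}\big),
\]
in agreement with Theorem~\ref{main}.

\end{document}
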